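\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathcal B}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ex}{\mathcal E}
\newcommand{\br}{\bar\rho}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf The Second Term of the Critical Density for Activated Random Walk on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the critical density of symmetric Activated Random Walk on $\Z^2$ with small sleep rate $\lambda$ is $\frac\lambda\pi\big(\ln\frac1\lambda+\ln\ln\frac1\lambda\big)+O(\lambda)$. We also find the stationary density of every finite box with the same accuracy.
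\end{abstract}

\section{Introduction}

Activated Random Walk (ARW) is a conservative particle system, studied as a model of self-organized criticality. We consider it on $\Z^2$. An active particle jumps at rate 1 to a uniformly chosen neighbor and, when alone at its site, falls asleep at rate $\lambda$. A sleeping particle does not move, and it wakes up as soon as another particle joins it. At time zero the particles are active, and their law is translation-ergodic with density $\zeta$.

The system fixates a.s.\ if $\zeta<\zeta_c(\lambda)$ and stays active a.s.\ if $\zeta>\zeta_c(\lambda)$, where the \textit{critical density} $\zeta_c(\lambda)\in(0,1]$ does not depend on the initial law \cite{RS12,RSZ19,Rol20}. We determine $\zeta_c(\lambda)$ up to an error of order $\lambda$. Throughout the paper we write
$$L:=\ln(1/\lambda).$$

\begin{theorem}\label{thm:main}
There is a constant $C$ such that for all $\lambda\le 1/e$,
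$$\Big|\zeta_c(\lambda)-\frac{\lambda}{\pi}\,(L+\ln L)\Big|\le C\lambda .$$
Moreover, $\zeta_c(\lambda)\le\frac\lambda\pi(L+\ln L+4)$ for all small enough $\lambda$.
\end{theorem}

Let $\theta(\lambda)$ be the probability that a lone particle falls asleep at its starting point. Equivalently, $1/\theta(\lambda)$ is the mean number of sites that it visits. One has $\theta(\lambda)=\frac\lambda\pi L+O(\lambda)$; see (\ref{eq:g}) below.

\begin{corollary}\label{cor:gap}
As $\lambda\to0$, we have $\zeta_c(\lambda)-\theta(\lambda)\sim\frac\lambda\pi\ln\ln\frac1\lambda$.
\end{corollary}

The existence of an active phase on $\Z^2$ at densities below one is due to Hu \cite{Hu22}, who proved $\zeta_c\le C/L$, and independently to Forien and Gaudilli\`ere \cite{FG22}. Asselah, Forien and Gaudilli\`ere \cite{AFG24} lowered the bound to $\lambda L^a$ with an unspecified exponent $a$. They also proposed the heuristic $\zeta_c\approx\theta$, according to which a particle at criticality wakes one other particle on average. Kaufman and Meisel \cite{KM25} proved the inequality $\zeta_c\ge\theta$ and showed that it is asymptotically sharp for transient walks. On $\Z$ the order of $\zeta_c$ is $\sqrt\lambda$ \cite{ARS22}. Theorem \ref{thm:main} closes the gap between \cite{AFG24} and \cite{KM25}. Its main content is the second term, which by Corollary \ref{cor:gap} is missed by the one-particle heuristic. We do not prove that $\pi\zeta_c/\lambda-L-\ln L$ converges.

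The second term comes from a new length scale. A region of area $\alpha$ holds about $\lambda L\alpha/\pi$ sleeping particles, and we show that on the relevant scales this number fluctuates by at most the order $\sqrt{\lambda L\alpha}$. Such a fluctuation shifts the odometer by a comparable amount. On the other hand, it takes an odometer of order $L$ to hit a prescribed site. The fluctuations are therefore harmless up to $\alpha=L/\lambda$, whereas a single particle only explores a region of area $1/\lambda$. The area $L/\lambda$ corresponds to the Larkin length in the analogy between sandpiles and pinned interfaces \cite{LW15}. That analogy guided our choice of scales, but the proofs do not use it.

The same scale appears in finite volume. Let $\B_N:=\{-N,\dots,N\}^2$. Start from a configuration $\eta$ of active particles in $\B_N$, remove particles when they leave the box, and let $S(\B_N)$ be the number of particles that end up asleep.

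\begin{theorem}\label{thm:finite}
\begin{enumerate}[(i)]
\item There is a constant $C$ such that for all $\lambda\le1/e$ and $N\ge1$,
$$\bigg|\sup_\eta\frac{\E S(\B_N)}{|\B_N|}-\frac\lambda\pi\ln\min\Big\{N^2,\frac L\lambda\Big\}\bigg|\le C\lambda .$$
\item For all small enough $\lambda$, all $N\ge1$ and all $\eta$,
$$\Pp\Big(S(\B_N)\ge\frac\lambda\pi(L+\ln L+4)|\B_N|\Big)\le\exp\Big(-\frac{\lambda}{3L}|\B_N|\Big).$$
\end{enumerate}
\end{theorem}

The supremum in (i) is the stationary density of the driven-dissipative chain on $\B_N$; see Lemma \ref{lem:stationary}. Part (ii) improves the finite-volume theorem of \cite{Hu22}, and (i) shows that its threshold is optimal apart from the value of the constant 4.

\section{Site-wise representation}\label{sec:site-wise}

From now on $\lambda$ is sufficiently small. For $\lambda$ bounded away from zero, the two estimates with error $C\lambda$ are trivial. Constants $c,C,C_i$ are positive and absolute unless stated otherwise. Put $p:=\lambda/(1+\lambda)$ and $\N:=\{0,1,\dots\}$.

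\subsection*{Random walk notation}

Let $P$ be the transition matrix of simple random walk $(Y_t)$ on $\Z^2$, and let $\Delta:=P-I$. For finite $V\subset\Z^2$, let $\partial V$ be its outer vertex boundary, $P_V$ the restriction of $P$ to $V$, and $G_V:=(I-P_V)^{-1}$. The potential kernel $a\ge0$ satisfies \cite[Chapter 4]{LL10}
\begin{equation}\label{eq:a}
a(0)=0,\qquad \Delta a=\delta_0,\qquad a(x)=\tfrac2\pi\ln|x|+c_0+O(|x|^{-2}).
\end{equation}
Also $G_V(x,y)=\E_x\,a(Y_\tau-y)-a(x-y)$, where $\tau$ is the exit time from $V$. In particular, if $V$ is a square then
\begin{equation}\label{eq:G}
\tfrac2\pi\ln\operatorname{dist}(x,V^c)-C\le G_V(x,x)\le\tfrac1\pi\ln|V|+C .
\end{equation}
The series $\sum_kP^k(0,0)z^k$ equals $\frac2\pi\mathbf K(z)$, where the complete elliptic integral satisfies $\mathbf K(z)=\ln(4/\sqrt{1-z^2})+o(1)$ as $z\uparrow1$. Hence
\begin{equation}\label{eq:g}
g(s):=\sum_{k\ge0}\frac{P^k(0,0)}{(1+s)^{k+1}}=\frac1\pi\ln\frac8s+o(1)\qquad\text{as }s\downarrow0 .
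\end{equation}
Note that $\theta(\lambda)=\lambda g(\lambda)$.

\subsection*{Stacks and odometers}

We use the standard construction in \cite[Section 2]{Rol20}. Every site carries an independent stack of i.i.d.\ instructions. An instruction is a sleep instruction with probability $p$, and otherwise a jump to a uniform neighbor. To \textit{topple} a site holding an active particle is to execute its next instruction. A sleep instruction has no effect on a site with several particles. By the Abelian property, the outcome of stabilizing a finite set does not depend on the order of topplings. When each toppling is chosen on the basis of the instructions already read, the unread instructions remain i.i.d.\ and independent of the past.

Following \cite{Hu22}, let $n_{x,y}(m)$ count the jumps to $y$ among the first $m$ jump instructions at $x$. Let $\chi_x(m)$ indicate that a sleep instruction immediately precedes the $(m+1)$-th jump instruction at $x$. The $\chi_x(m)$ are i.i.d.\ Bernoulli$(p)$ and independent of the jump directions.

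Let $\eta\in\N^V$ be a configuration of active particles in a finite set $V$. The \textit{odometer} $M^V(\eta)\in\N^V$ counts the jumps from each site during the stabilization of $V$. We write $S^V(\eta)$ for the final set of sleeping particles, and identify sets with their indicator functions. For $m\in\N^V$ define
$$\eta^m(x):=\eta(x)+\sum_{y\in V}n_{y,x}(m_y)-m_x,\qquad x\in V.$$
The mass balance equation says that $S^V(\eta)=\eta^m$ for $m=M^V(\eta)$. Call $m$ \textit{stabilizing} for $\eta$ if $\eta^m(x)\le\chi_x(m_x)$ for all $x\in V$.

We need two facts about the infinite system. Let $\eta$ be i.i.d.\ Poisson with mean $\zeta$.
\begin{itemize}
\item[(F1)] If $\zeta>\zeta_c$, then $M_0^{\B_N}(\eta)\to\infty$ a.s.\ as $N\to\infty$; see \cite{RS12} or \cite[Section 2]{Rol20}.
\item[(F2)] If $\zeta<\zeta_c$, then $\E|S^{\B_N}(\eta)|/|\B_N|\to\zeta$; see \cite{RT18} or \cite[Theorem 2.11]{Rol20}.
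\end{itemize}
The three lemmas below are known, and we include their short proofs. The first is the least action principle.

\begin{lemma}\label{lem:least}
\begin{enumerate}[(i)]
\item $M:=M^V(\eta)$ is the least stabilizing field for $\eta$.
\item For $W\subseteq V$, define the inflow $I_W(x):=\sum_{y\in V\setminus W}n_{y,x}(M_y)$, $x\in W$. Then $M|_W=M^W(\eta+I_W)$ and $S^V(\eta)\cap W=S^W(\eta+I_W)$.
\end{enumerate}
In particular, $M^V(\eta)$ is non-decreasing in $\eta$ and in $V$.
\end{lemma}

\begin{proof}
The field $M$ is clearly stabilizing. When the current jump counts are $m'$, a jump from $x$ requires $\eta^{m'}(x)>\chi_x(m'_x)$, because only a second particle can override a sleep instruction. If $m$ is stabilizing, $m'\le m$ and $m'_x=m_x$, then $\eta^{m'}(x)\le\eta^m(x)\le\chi_x(m'_x)$. So the jump counts never exceed $m$, which proves (i).

The field $M|_W$ is stabilizing for $\eta+I_W$ in $W$. Replace it by the least such field. This does not increase $\eta^M$ outside $W$, so the result is stabilizing in $V$. By (i), the replacement changed nothing.
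\end{proof}

We will sometimes \textit{push} a particle, that is, move it along the jump instructions while discarding the sleep instructions it meets. Suppose the extra particle of $\eta+\delta_x$ is pushed for a fixed number of steps or until it leaves $V$. Let $v$ be its jump counts and $y$ its final position. Its path is a simple random walk, and the remaining stacks are independent of the path and have the original law. Marking with a prime the quantities computed from the remaining stacks, we have on $V$
\begin{equation}\label{eq:push}
(\eta+\delta_x)^{v+m}=\big((\eta+\delta_y)^m\big)',\qquad \chi_z(v_z+m_z)=\chi'_z(m_z).
\end{equation}

The two parts of the next lemma come from Levine and Liang \cite{LL24} and from Forien \cite{For25}, respectively.

\begin{lemma}\label{lem:stationary}
\begin{enumerate}[(i)]
\item The law $\nu_V$ of $S^V(\eta)$ is the same for all $\eta\ge\one$. Hence $\nu_V$ is invariant under adding an active particle at any given site and stabilizing.
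\item For every $\eta\in\N^V$, the number $|S^V(\eta)|$ is stochastically dominated by $|S|$ under $\nu_V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), first topple only sites with at least two particles. This walks the surplus particles out of $V$ and leaves the configuration $\one$. For (ii), push the extra particle of $\eta+\delta_x$ out of $V$. The total mass $\sum_{z\in V}(\eta+\delta_x)^m(z)$ is non-increasing in $m$. By (\ref{eq:push}) and Lemma \ref{lem:least}, it follows that $|S^V(\eta+\delta_x)|\ge|S^V(\eta)'|$. Repeat this for every $x\in V$.
\end{proof}

The last lemma is the bound of Kaufman and Meisel \cite{KM25}, which rests on the weak stabilization of Stauffer and Taggi \cite{ST18}. A lone particle started at $x$ falls asleep at $x$ without leaving $V$ with probability
\begin{equation}\label{eq:theta}
\theta_V(x):=p\sum_{k\ge0}(1-p)^kP_V^k(x,x)\ge p\,G_V(x,x)-p^2|V|\,G_V(x,x)^2 .
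\end{equation}
The inequality holds because $\sum_kkP_V^k(x,x)\le\sum_yG_V(x,y)^2\le|V|G_V(x,x)^2$.

\begin{lemma}\label{lem:chance}
If a configuration of active and sleeping particles in $V$ has an active particle at $x$, then $x$ is occupied after stabilization with probability at least $\theta_V(x)$.
\end{lemma}

\begin{proof}
Let $\theta'$ be the infimum of this probability over all such configurations. Stabilize, but topple $x$ only when it holds at least two particles. This leaves one active particle, located at $x$. With probability $p$ it falls asleep at once. With some probability $r<1$, which does not depend on the other particles, it leaves $x$ and returns before reading a sleep instruction or leaving $V$. Thus $\theta'\ge p+r\theta'$, whereas $\theta_V(x)=p+r\theta_V(x)$.
\end{proof}

\section{Balanced states}\label{sec:reduction}

Here we state four estimates and deduce both theorems from them. Set
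$$\mu:=\frac{2\lambda}{L},\qquad \br:=p\,g(\mu),\qquad \kappa:=\int_0^\mu\big(g(s)-g(\mu)\big)\,ds .$$
By (\ref{eq:g}), as $\lambda\to0$,
\begin{equation}\label{eq:rhobar}
\br=\frac\lambda\pi\big(L+\ln L+\ln4+o(1)\big),\qquad \kappa=\Big(\frac1\pi+o(1)\Big)\mu\le\mu .
\end{equation}
The first estimate compares $\nu_V$ with a Poisson field of intensity $\br$, at a cost of $\kappa$ per site.

\begin{lemma}\label{lem:laplace}
For every finite $V$ and every $h:V\to[0,\infty)$,
$$\ln\E_{\nu_V}e^{\ip hS}\le\br\sum_{x\in V}\big(e^{h(x)}-1\big)+\kappa|V| .$$
\end{lemma}

A \textit{test function of area} $\alpha$ is a function $f:\Z^2\to[0,1]$ that vanishes outside a box $\B_s$ with $|\B_s|=\alpha$. Given $f$ and $S$, define
$$\Phi_x:=\sum_{y\in V}f(y-x)(S_y-\br),\qquad \Ex_V(f,S):=\sum_{x\in\Z^2}(\Phi_x)_+ .$$
The \textit{excess} $\Ex_V$ is subadditive under disjoint unions of the sets $V$, and
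\begin{equation}\label{eq:trivial}
\Ex_V(f,S)\le\alpha\,|S\cap V| .
\end{equation}
We call $f$ \textit{admissible} for $V$ if $1/\br\le\alpha\le\min\{|V|,1/\mu\}$.

\begin{lemma}\label{lem:excess}
If $V$ is a square and $f$ is admissible, then
$$\E_{\nu_V}\Ex_V(f,S)\le9\sqrt{\br\alpha}\,|V|,\qquad \nu_V\Big(\Ex_V(f,S)>10\sqrt{\br\alpha}\,|V|\Big)\le e^{-\mu|V|}.$$
\end{lemma}

Now let $S$ be any random set of sleeping particles in a square $V$, and let $o$ be an independent uniform site of $V$. Let $S^j$ be the result of adding $j$ active particles at $o$ and stabilizing with fresh instructions. We say that $S$ is \textit{balanced} if
\begin{itemize}
\item[(A)] the laws of $(o,S^1)$ and $(o,S)$ are within $\lambda^2$ in total variation;
\item[(B)] $\E\,\Ex_V(f,S)\le11\sqrt{\br\alpha}\,|V|$ for every admissible $f$.
\end{itemize}
The next lemma is the heart of the paper.

\begin{lemma}\label{lem:lower}
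If $S$ is balanced in a square $V$, then
$$\frac{\E|S|}{|V|}\ge\frac\lambda\pi\ln\min\Big\{|V|,\frac L\lambda\Big\}-C\lambda .$$
\end{lemma}

\begin{lemma}\label{lem:super}
Let $\eta$ be i.i.d.\ Poisson with mean $\zeta>\zeta_c(\lambda)$, and let $V=\{1,\dots,2^n\}^2$. Then $S^V(\eta)$ is balanced for all large enough $n$.
\end{lemma}

Lemmas \ref{lem:laplace} and \ref{lem:excess} are proved in Section \ref{sec:det}, Lemma \ref{lem:lower} in Sections \ref{sec:avalanche} and \ref{sec:return}, and Lemma \ref{lem:super} in Section \ref{sec:super}.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By Lemma \ref{lem:stationary}, we only need to consider $\nu_V$ with $V=\B_N$. Apply Lemma \ref{lem:laplace} with the constant function $h=2/L$. Since $(e^h-1)/h=1+1/L+O(L^{-2})$, (\ref{eq:rhobar}) gives
\begin{equation}\label{eq:upper}
\frac1{h|V|}\ln\E_{\nu_V}e^{h|S|}\le\frac\lambda\pi\big(L+\ln L+\ln4+2+o(1)\big),
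\end{equation}
uniformly in $V$. Part (ii) follows from Markov's inequality, because $\frac2\pi(2-\ln4)>\frac13$.

By Jensen's inequality, the right-hand side of (\ref{eq:upper}) bounds $\E_{\nu_V}|S|/|V|$. The one-point case of Lemma \ref{lem:det} below and (\ref{eq:G}) bound the same quantity by $\frac\lambda\pi\ln|V|+C\lambda$. This is the upper bound in (i). A sample from $\nu_V$ is balanced by Lemmas \ref{lem:stationary} and \ref{lem:excess}, so the lower bound follows from Lemma \ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\zeta<\zeta_c$, then (F2) and Theorem \ref{thm:finite}(ii) give $\zeta\le\frac\lambda\pi(L+\ln L+4)$. If $\zeta>\zeta_c$, then for a large dyadic square $V$, Lemmas \ref{lem:super} and \ref{lem:lower} give
\[
\zeta\ge\frac{\E|S^V(\eta)|}{|V|}\ge\frac\lambda\pi(L+\ln L)-C\lambda.\qedhere
\]
\end{proof}

\section{Determinant bound}\label{sec:det}

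For a single site, the following inequality is known from \cite{ST18,Tag19}; see also \cite{KM25}. As in \cite{Hu22}, the proof counts solutions of the mass balance equation and pays a factor $p$ for each prescribed sleeping particle. A related count of equilibria by determinants was used in \cite{FLRT18} to bound depinning thresholds.

\begin{lemma}\label{lem:det}
For all finite sets $A\subseteq V$,
$$\nu_V(A\subseteq S)\le p^{|A|}\det\big(G_V(y,z)\big)_{y,z\in A}.$$
\end{lemma}

\begin{proof}
Fix $x\in A$, and put $W:=V\setminus\{x\}$ and $A':=A\setminus\{x\}$. We have
$$G_W(y,z)=G_V(y,z)-\frac{G_V(y,x)G_V(x,z)}{G_V(x,x)},$$
so the determinant in the lemma equals $G_V(x,x)\det(G_W(y,z))_{y,z\in A'}$. By induction on $|A|$, it suffices to show that
\begin{equation}\label{eq:peel}
\nu_V(A\subseteq S)\le p\,G_V(x,x)\,\nu_W(A'\subseteq S).
\end{equation}

Using the same stacks throughout, define for $k,m\in\N$
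$$m(k):=M_x^V(\one+k\delta_x),\qquad S(k):=S^V(\one+k\delta_x),\qquad T(m):=S^W\big(\one+n_{x,\cdot}(m)\big).$$
Each $S(k)$ has law $\nu_V$. Each $T(m)$ has law $\nu_W$ and is independent of $\chi_x(m)$.

Suppose that $A\subseteq S(k)$. Then $\chi_x(m(k))=1$ and, by Lemma \ref{lem:least}(ii), $A'\subseteq T(m(k))$. Moreover, $k$ can be recovered from $m(k)$ and the stacks. Indeed, $m(k)$ determines the odometer $(M_y)_{y\in W}$ by the same lemma, and the mass balance equation at $x$ reads $k=m(k)-\sum_{y\in W}n_{y,x}(M_y)$. Since $m(k)$ is non-decreasing, we obtain
\begin{equation}\label{eq:count}
\sum_{k=1}^n1\{A\subseteq S(k)\}\le\sum_{m=0}^{m(n)}\chi_x(m)\,1\{A'\subseteq T(m)\}.
\end{equation}

Walking the $n$ surplus particles out of $V$ first shows that $m(n)/n\to G_V(x,x)$ in probability. For $u>G_V(x,x)$, (\ref{eq:count}) gives
$$n\,\nu_V(A\subseteq S)\le(un+1)\,p\,\nu_W(A'\subseteq S)+n\,\Pp\big(m(n)>un\big).$$
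Divide by $n$, let $n\to\infty$ and then let $u\downarrow G_V(x,x)$. This proves (\ref{eq:peel}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:laplace}]
Put $v_x:=p(e^{h(x)}-1)$. Expanding the product $e^{\ip hS}=\prod_x(1+(e^{h(x)}-1)S_x)$ and applying Lemma \ref{lem:det} to each term, we get
$$\ln\E_{\nu_V}e^{\ip hS}\le\Lambda(v):=\ln\det\big(I+\operatorname{diag}(v)G_V\big).$$
Up to an additive constant, $\Lambda(v)$ equals $\ln\det(I-P_V+\operatorname{diag}(v))$. As $I-P_V$ is positive definite, $\Lambda$ is concave on $[0,\infty)^V$. Its partial derivatives at the constant vector $s\one$ are
$$g_x(s):=\big((1+s)I-P_V\big)^{-1}(x,x)=\sum_{k\ge0}\frac{P_V^k(x,x)}{(1+s)^{k+1}}.$$
Bounding $\Lambda$ by its tangent plane at $\mu\one$, and using $\Lambda(0)=0$, we find
$$\Lambda(v)\le\sum_xv_x\,g_x(\mu)+\sum_x\int_0^\mu\big(g_x(s)-g_x(\mu)\big)\,ds .$$
Since $P_V^k(x,x)\le P^k(0,0)$, termwise comparison gives $g_x(\mu)\le g(\mu)$ and $g_x(s)-g_x(\mu)\le g(s)-g(\mu)$ for $s\le\mu$.
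\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:excess}]
Let $\alpha=|\B_s|$ and $t:=(\br\alpha)^{-1/2}\le1$. Split the sites $x$ for which $x+\B_s$ meets $V$ into $\alpha$ residue classes modulo $2s+1$. Each class $\Gamma$ has at most $9|V|/\alpha$ elements.

For $\Gamma'\subseteq\Gamma$, the function $h=t\sum_{x\in\Gamma'}f(\cdot-x)$ takes values in $[0,t]$, so $e^h-1-h\le t^2$. By Lemma \ref{lem:laplace},
$$\E_{\nu_V}\exp\Big(t\sum_{x\in\Gamma'}\Phi_x\Big)\le e^{(\br t^2+\mu)|V|}\le e^{2|V|/\alpha}.$$
Summing over all $\Gamma'\subseteq\Gamma$ and using $9\ln2+2<9$, we get
$$\E_{\nu_V}\exp\Big(t\sum_{x\in\Gamma}(\Phi_x)_+\Big)\le e^{9|V|/\alpha}.$$
By convexity, averaging over the classes gives $\E_{\nu_V}\exp(t\,\Ex_V/\alpha)\le e^{9|V|/\alpha}$. The two claims follow from Jensen's and Markov's inequalities, since $1/\alpha\ge\mu$.
\end{proof}

\section{Avalanche estimate}\label{sec:avalanche}

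In this section and the next, $S$ is balanced in a square $V$. Set
$$\rho:=\frac{\E|S|}{|V|}=\Pp(o\in S),\qquad \beta:=\frac1\pi\ln\min\Big\{|V|,\frac L\lambda\Big\},\qquad K:=\beta-\frac\rho\lambda .$$
Lemma \ref{lem:lower} asserts that $K\le C$. By (A) and Lemma \ref{lem:chance}, $\rho\ge\E\,\theta_V(o)-\lambda^2$. If $|V|\le\lambda^{-1}L^{-2}$, then (\ref{eq:theta}) and (\ref{eq:G}) show that this is at least $\frac\lambda\pi\ln|V|-C\lambda$, and we are done. We may therefore assume that
\begin{equation}\label{eq:standing}
|V|\ge\lambda^{-1}L^{-2}\qquad\text{and}\qquad K\ge1 .
\end{equation}
In particular $\rho\le\br$. We will prove the self-bounding inequality $K\le C\ln(eK)$.

We use coordinates centered at $o$, so that $V$ is a randomly placed square containing the origin. Define
$$R:=\lambda^{-1/2}L^{-2},\qquad b_1:=\tfrac2\pi\ln R+c_0,\qquad d:=\tfrac2\pi\ln L,\qquad b_0:=b_1-d .$$
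Up to negligible errors, $b_1$ and $b_0$ are the values of $a$ at distances $R$ and $R/L$. Note that $\beta-b_0\le C\ln L$.

We measure odometers against weights built from the potential kernel. For $b>0$, let $\Psi_b$ be the convex $C^1$ function
$$\Psi_b(s):=\begin{cases}b+\frac1\pi\big(e^{\pi(s-b)}-1\big),&s\le b,\\ s,&s\ge b,\end{cases}$$
and put
$$\omega_b:=\Delta(\Psi_b\circ a),\qquad f_b:=\Psi_{b+1}\circ a-\Psi_b\circ a,\qquad E_b:=\{a<b\}\cup\partial\{a<b\}.$$
Then $\Delta f_b=\omega_{b+1}-\omega_b$. By (\ref{eq:a}), $E_b$ lies within distance $Ce^{\pi b/2}$ of the origin.

\begin{lemma}\label{lem:weights}
The weight $\omega_b$ is non-negative and vanishes outside $E_b$. The function $f_b$ takes values in $[0,1]$, vanishes outside $E_{b+1}$, and satisfies $f_b(0)\ge1-e^{-\pi b}$. For all $x$,
\begin{equation}\label{eq:gradient}
\frac14\sum_{y\sim x}\big(f_b(y)-f_b(x)\big)^2\le C_1\,\omega_{b+1}(x).
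\end{equation}
\end{lemma}

\begin{proof}
The claims on supports are immediate. The bounds on $f_b$ follow from $\partial_b\Psi_b(s)=(1-e^{\pi(s-b)})_+$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
\omega_b(x)=\Psi_b'(a(x))\,\Delta a(x)+\frac14\sum_{y\sim x}\int_{J_{xy}}|a(y)-s|\,\Psi_b''(s)\,ds,
\end{equation}
where $J_{xy}$ is the interval between $a(x)$ and $a(y)$. All terms are non-negative.

Let $J:=J_{xy}\cap(-\infty,b+1)$. Its length is bounded by (\ref{eq:a}), so $\Psi_{b+1}''(s)=\pi e^{\pi(s-b-1)}$ varies by a bounded factor on $J$. The derivative of $\Psi_{b+1}-\Psi_b$ vanishes above $b+1$. Below $b+1$, its square is at most $e^{\pi(s-b)}\le C\Psi''_{b+1}(s)$. Thus $f_b(y)=f_b(x)$ if $J$ is empty, and otherwise
$$\big(f_b(y)-f_b(x)\big)^2\le C|J|^2\inf_J\Psi_{b+1}''\le C\int_J|a(y)-s|\,\Psi_{b+1}''(s)\,ds .$$
Average over $y\sim x$ and use (\ref{eq:taylor}) with $b+1$ in place of $b$.
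\end{proof}

Let $U^j_x$ be the number of jumps from $x$ in the avalanche that turns $S$ into $S^j$. Define
$$X_b^j:=1\{E_b\subseteq V\}\,\ip{\omega_b}{U^j},\qquad F(b,j,w):=\frac1j\,\E\min\{X_b^j,w\}.$$
The truncation at $w$ is essential. Rare, very large avalanches may carry most of the mean odometer, but they contribute little to the probability that the origin is occupied. The next lemma shows that each scale adds almost one to the truncated mean, provided that enough particles are added at once.

\begin{lemma}\label{lem:step}
There is a constant $C_0$ such that the following holds for all $w\in[0,L]$ and all positive integers $j,j'\le L$.
\begin{enumerate}[(i)]
\item If $j$ divides $j'$, then $F(b,j,w)\ge F(b,j',w)-\lambda$ for every $b>0$.
\item If $b_0\le b\le\beta-C_0$, then
$$F(b,j,w+j)\ge\Big(1-\frac{C_1}{\sqrt L}\Big)F(b+1,j,w)+1-\frac Cj\Big(KLe^{-\pi(\beta-b)/2}+\sqrt L\Big).$$
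\end{enumerate}
\end{lemma}

\begin{proof}
The sequence $(o,S^i)_{i\ge0}$ is a Markov chain. By (A), the laws of $(o,S^i)$ and $(o,S)$ are therefore within $i\lambda^2$ in total variation.

For (i), add the $j'$ particles in groups of $j$. Then $X_b^{j'}$ is a sum of $j'/j$ non-negative terms, each of which has a law within $L\lambda^2$ of the law of $X_b^j$. The claim follows because $\min\{\cdot,w\}$ is subadditive and $L^2\lambda^2\le\lambda$.

For (ii), we first bound the change in the configuration. The function $f:=f_b$ is a test function of some area $\alpha\le Ce^{\pi b}$. If $C_0$ is large, then $\alpha\le e^{\pi\beta}/2\le\min\{|V|,1/\mu\}$. We have $\E\,\Ex_V(f,S)\le11\sqrt{\br\alpha}\,|V|$, by (B) if $\alpha\ge1/\br$ and by (\ref{eq:trivial}) and $\rho\le\br$ otherwise. Moreover $|\Phi_x|=2(\Phi_x)_+-\Phi_x$ and $\sum_x\Phi_x=(|S|-\br|V|)\sum_yf(y)$. As $o$ is uniform, it follows that
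$$\E|\Phi_o|\le22\sqrt{\br\alpha}+(\br-\rho)\alpha .$$
Put $z:=e^{-\pi\beta}L/\lambda\ge1$. By (\ref{eq:rhobar}),
$$\br-\rho\le\lambda\big(K+C+\tfrac1\pi\ln z\big)\le CK\lambda\sqrt z\le CK\sqrt{\lambda L/\alpha}.$$
Hence $\E|\Phi_o|\le CK\sqrt{\lambda L\alpha}\le CKLe^{-\pi(\beta-b)/2}$. Replacing $S$ by $S^j$ changes $\E|\Phi_o|$ by at most $\alpha j\lambda^2\le1$. Therefore
\begin{equation}\label{eq:change}
\E\,\big|\ip f{S^j-S}\big|\le CKLe^{-\pi(\beta-b)/2}+1 .
\end{equation}

Next we bound the noise in the jumps. Condition on $(o,S)$ and suppose that $E_{b+1}\subseteq V$. With $\varepsilon:=L^{-1/2}$, define
$$Z:=\sum_{\text{jumps }x\to y}\big[f(x)-f(y)+\Delta f(x)-C_1\varepsilon\,\omega_{b+1}(x)\big],$$
where the sum runs over the avalanche from $S$ to $S^j$. For a uniform neighbor $y$ of $x$, (\ref{eq:gradient}) gives
$$\E\,e^{\varepsilon(f(x)-f(y))}\le1-\varepsilon\Delta f(x)+C_1\varepsilon^2\omega_{b+1}(x).$$
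So the exponentials of the partial sums of $\varepsilon Z$ form a supermartingale. By Fatou's lemma $\E e^{\varepsilon Z}\le1$, and hence $\E Z_+\le\sqrt L$.

The terms $f(x)-f(y)$ telescope to $jf(0)-\ip f{S^j-S}$. Thus
$$X_b^j=(1-C_1\varepsilon)X_{b+1}^j+jf(0)-\ip f{S^j-S}-Z,$$
and since $0\le f(0)\le1$,
$$\min\{X_b^j,w+j\}\ge(1-C_1\varepsilon)\min\{X_{b+1}^j,w\}+jf(0)-\big|\ip f{S^j-S}\big|-Z_+ .$$
The complementary event $E_{b+1}\not\subseteq V$ has probability at most $Ce^{-\pi(\beta-b)/2}$, and on it $X_b^j\ge0=X_{b+1}^j$. Now take expectations, divide by $j$, and use (\ref{eq:change}) and $f(0)\ge1-\sqrt\lambda$. All errors are covered by the last term in (ii), because $j\le L$ and $K\ge1$.
\end{proof}

Summing over scales gives an estimate for the avalanche of a single particle. Write $X:=X_{b_0}^1$.

\begin{lemma}\label{lem:avalanche}
For all $0<w\le L$,
$$\E\min\{X,w\}\ge\beta-b_0-C\ln(eKL/w).$$
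\end{lemma}

\begin{proof}
Let $k:=\lfloor\beta-b_0-C_0-\frac2\pi\ln(KL/w)\rfloor$. If $k\le0$ or $w<L^{7/8}$, then the right-hand side is negative for large $C$, since $\beta-b_0\le C\ln L$. So assume that $1\le k\le C\ln L$ and $w\ge L^{7/8}$.

For $1\le i\le k$, let $j_i$ be the largest power of two not exceeding $\max\{2^{-i-1}w,L^{3/4}\}$. Then $j_{i+1}$ divides $j_i$, and $\sum_ij_i\le w/2+kL^{3/4}\le w$. Put $F_0:=0$ and
$$F_i:=F(b_0+k-i,\;j_i,\;j_1+\dots+j_i).$$
At the level $b=b_0+k-i$ we have $KLe^{-\pi(\beta-b)/2}\le we^{-\pi i/2}$. Part (ii) of Lemma \ref{lem:step}, followed by part (i) when $i\ge2$, gives
$$F_i\ge\Big(1-\frac{C_1}{\sqrt L}\Big)F_{i-1}+1-C\Big((2e^{-\pi/2})^i+L^{-1/4}\Big).$$
The errors have a bounded sum over $i\le k$, since $2e^{-\pi/2}<1$. Hence
$$F_k\ge k\,(1-C_1/\sqrt L)^k-C\ge k-C .$$
Finally, $F(b_0,1,w)\ge F(b_0,j_k,w)-\lambda\ge F_k-\lambda$.
\end{proof}

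\section{Returns to the origin}\label{sec:return}

We now convert Lemma \ref{lem:avalanche} into a lower bound on the probability that the avalanche comes back to the origin. Let $D:=\{x\in\Z^2:|x|<R\}$, and let $\tau$ be the exit time from $D$. The \textit{weight} of a walk stopped at $\tau$ is $\sum_{t<\tau}\omega_{b_0}(Y_t)$.

\begin{lemma}\label{lem:passage}
\begin{enumerate}[(i)]
\item For $x\in D$, we have $\E_x\tau\le CR^2L\;\Pp_x(Y\text{ hits }0\text{ before }\tau)$.
\item There are numbers $d'\ge d$ and $\gamma=b_1+O(1)$ such that the following holds conditionally on any value of $Y_\tau$. A walk from $x\in\partial\{a<b_0\}$ has mean weight at most $d'$, and hits $0$ before $\tau$ with probability at least $d'/\gamma$. A walk from $0$ has mean weight at most $d+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eq:a}), $a=b_1+O(1/R)$ on $\partial D$, so $G_D(0,0)=b_1+O(1/R)$. The probability of hitting $0$ from $x$ is $G_D(x,0)/G_D(0,0)$.

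For (i), the martingale $|Y_t|^2-t$ gives $\E_x\tau\le CR(R+1-|x|)$. It remains to note that $G_D(x,0)\ge c(R+1-|x|)/R$. For $|x|\le R-\frac12$ this follows from (\ref{eq:a}) and $|Y_\tau|\ge R$. Every other point of $D$ has a neighbor in that region.

For (ii), let $H(x,z):=\Pp_x(Y_\tau=z)$, a non-negative harmonic function of $x\in D$. The set $E_{b_0}$ has radius $O(R/L)$. The Harnack inequality and the difference estimate \cite[Section 6.3]{LL10} therefore give
$$H(x,z)=(1+O(1/L))\,H(0,z)\qquad\text{for }x\in E_{b_0},\ z\in\partial D.$$
Given $Y_\tau=z$, the mean weight and the hitting probability are
$$\sum_yG_D(x,y)\,\omega_{b_0}(y)\frac{H(y,z)}{H(x,z)}\qquad\text{and}\qquad\frac{G_D(x,0)}{G_D(0,0)}\,\frac{H(0,z)}{H(x,z)}.$$
We also have $\sum_yG_D(x,y)\,\omega_{b_0}(y)=\E_x\,a(Y_\tau)-\Psi_{b_0}(a(x))$. For $x\in\partial\{a<b_0\}$ we have $a(x)=b_0+O(L/R)$, so the two quantities equal $(1+O(1/L))\,d$ and $(1+O(1/L))\,d/b_1$. Since $b_1\le L$, we can take $d'=(1+C/L)d$ and $\gamma=b_1+C'$ with suitable constants. For $x=0$, use $\Psi_{b_0}(0)\ge b_0-1/\pi$.
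\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
Let $\mathcal C$ be the event that $D\subseteq V$ and $S\cap D=\emptyset$. By (\ref{eq:standing}),
$$\Pp(\mathcal C^c)\le CR/\sqrt{|V|}+\rho|D|\le C/L .$$
Order the sites of $V$ with those of $D$ first. Run the avalanche from $S$ to $S^1$ by always toppling the first site that holds an active particle. Let $\mathcal R$ be the event that $\mathcal C$ holds, the added particle leaves $D$, and some particle arrives at $0$ afterwards.

Given $\mathcal C$, the added particle falls asleep at $0$ before leaving $D$ with probability $\theta_D(0)$, and this ends the avalanche. On the disjoint event $\mathcal R$, apply Lemma \ref{lem:chance} at the time of the arrival, noting that $\theta_V(0)\ge\theta_D(0)$. We obtain
$$\Pp(0\in S^1)\ge\theta_D(0)\big(\Pp(\mathcal C)+\Pp(\mathcal R)\big).$$
By (\ref{eq:theta}), $\theta_D(0)\ge\lambda(b_1-1)$. Using (A), we conclude that
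\begin{equation}\label{eq:twochances}
\rho/\lambda\ge b_1+\gamma\,\Pp(\mathcal R)-C .
\end{equation}

To estimate $\Pp(\mathcal R)$, define on $\mathcal C$ a \textit{modified avalanche}. It uses the same stacks and the same toppling rule, but skips all sleep instructions in $D$. At any time there is at most one particle in $D$, and it walks until it leaves $D$. Call such a walk a \textit{visit}. If a visit meets $E_{b_0}$, call its part from the first time in $E_{b_0}$ onwards a \textit{passage}. Passage number $0$ starts at the origin. The later passages, numbered $1,\dots,\mathcal N$, start in $\partial\{a<b_0\}$. Let $\tilde X$ be the total weight of all passages. Outside $\mathcal C$, set $\mathcal N=\tilde X=0$.

Let $\mathcal G$ record $(o,S)$ and the whole modified avalanche, except that of each passage it records only the two endpoints. A passage affects the configuration only through its endpoints. So, given $\mathcal G$, the passages are independent random walks conditioned on their exit points. Put $n_0:=\lceil L\rceil$ and $\mathcal N':=\min\{\mathcal N,n_0\}$, which is $\mathcal G$-measurable.

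Let $\mathcal A$ be the event that $\mathcal C$ holds and that no sleep instruction is skipped before passage $n_0$ is completed or the modified avalanche ends. On $\mathcal A$, the two avalanches agree up to that time. At most $n_0+1$ visits up to that time hit $0$. Summing Lemma \ref{lem:passage}(i) over the visits shows that they make at most $CR^2L(n_0+1)$ jumps in expectation. Each of these jumps is preceded by a sleep instruction with probability $p$, independently of the modified avalanche. Hence
$$\Pp(\mathcal A^c)\le\Pp(\mathcal C^c)+CpR^2L^2\le C/L .$$

On $\mathcal A\cap\{\mathcal N<n_0\}$ we have $X=\tilde X$. By Lemma \ref{lem:passage}(ii), $\E[\tilde X\mid\mathcal G]\le d+1+d'\mathcal N$. On $\{\mathcal N\ge n_0\}$ we have $d'\mathcal N'\ge L$. The conditional Jensen inequality now gives, for $w\le L$,
\begin{equation}\label{eq:XN}
\E\min\{X,w\}\le\E\min\{d'\mathcal N',w\}+d+C .
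\end{equation}

If $\mathcal A$ holds and one of the passages $1,\dots,\mathcal N'$ hits $0$, then $\mathcal R$ holds. Let $\xi$ be an independent exponential variable with mean $\gamma$. By Lemma \ref{lem:passage}(ii) again,
$$\gamma\,\Pp(\mathcal R)\ge\gamma\,\E\big[1-e^{-d'\mathcal N'/\gamma}\big]-C=\E\min\{d'\mathcal N',\xi\}-C .$$
Apply (\ref{eq:XN}) and Lemma \ref{lem:avalanche} with $w=\min\{\xi,L\}$. Since $\gamma\ge cL$, we have $\E\ln(L/w)\le C$. It follows that
$$\gamma\,\Pp(\mathcal R)\ge\beta-b_0-d-C\ln(eK)=\beta-b_1-C\ln(eK).$$
Inserting this into (\ref{eq:twochances}) gives $K\le C\ln(eK)$. So $K$ is bounded by an absolute constant.
\end{proof}

\section{Supercritical states}\label{sec:super}

It remains to prove Lemma \ref{lem:super}. Here $\lambda$ and $\zeta>\zeta_c(\lambda)$ are fixed, and constants may depend on both. Write $M:=M^V(\eta)$ and $S:=S^V(\eta)$. By (F1), translation invariance and monotonicity in $V$,
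\begin{equation}\label{eq:diverge}
M_{o+x}\to\infty\quad\text{in probability as }n\to\infty,\text{ for every }x\in\Z^2 .
\end{equation}
We need no rate in (\ref{eq:diverge}). For (A), we move the added particle first, in the spirit of \cite{LL24,HJJM25}. For (B), we sum over all possible boundary flows, as in \cite{Hu22}, on squares whose size is adapted to the odometer.

\begin{lemma}\label{lem:fill}
Let $Q$ be a square of sufficiently large side $r$, and let $\sigma\in\N^Q$ have at least $r^{10}$ particles. Then the law of $S^Q(\sigma)$ is within $e^{-cr^4}$ of $\nu_Q$ in total variation.
\end{lemma}

\begin{proof}
For any $x,y\in Q$, a walk from $x$ hits $y$ before leaving $Q$ with probability at least $cr^{-6}$. Indeed, in continuous time its two coordinates are independent. At time $Cr^2$ with $C$ large, the first term dominates the sine expansion of the killed one-dimensional kernel, because $|\sin k\vartheta|\le k|\sin\vartheta|$. That kernel is then at least $cr^{-3}$.

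While some site holds two particles, move one of them until it is alone or has left $Q$. This produces at least $r^{10}-r^2$ walks, and no particle falls asleep. As long as there is an empty site, each walk fills one with conditional probability at least $cr^{-6}$. By a binomial tail bound, we reach the configuration $\one$ with probability at least $1-e^{-cr^4}$. From there the final law is $\nu_Q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:super}]
We first check (A). By the Abelian property, we may take $S^1=S^V(\eta+\delta_o)$. Fix $T$, and push the extra particle for $T$ steps, with jump counts $v$ and endpoint $Y_T$. By (\ref{eq:diverge}), with probability tending to one its path stays in $V$ and $M^V(\eta+\delta_o)\ge v$. On this event, (\ref{eq:push}) shows that $M^V(\eta+\delta_o)-v$ is the least stabilizing field for $\eta+\delta_{Y_T}$ with the remaining stacks. Therefore $S^1=S^V(\eta+\delta_{Y_T})'$.

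Given $o$, the law of $\eta+\delta_{Y_T}$ has density $\sum_xP^T(o,x)\eta(x)/\zeta$ with respect to the law of $\eta$. This density has variance $P^{2T}(0,0)/\zeta$. So the distance in (A) is at most $\sqrt{P^{2T}(0,0)/\zeta}$, plus a term that vanishes as $n\to\infty$. Taking $T$ large proves (A).

For (B), fix an admissible $f$. All estimates below are uniform in $f$. Call a dyadic subsquare $Q\subseteq V$ of side $r$ \textit{flooded} if its total inflow satisfies $|I_Q|\ge r^{10}$. The square $V$ itself is not flooded, and the maximal flooded squares are disjoint. Let $Q\ne V$ have dyadic parent $Q'$. Call $Q$ \textit{good} if
\begin{enumerate}[(a)]
\item $(2r)^{10}+\sum_{x\in Q'}M_x^{Q'}\big(\eta+(2r)^{10}\one\big)\le r^{15}$;
\item $\Ex_Q\big(f,S^Q(\eta+v)\big)\le10\sqrt{\br\alpha}\,|Q|$ for every $v\in\N^Q$ that is supported on the sites adjacent to $Q^c$ and has total mass in $[r^{10},r^{15}]$.
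\end{enumerate}
Pushing all particles out of $Q'$ produces a stabilizing field, so the sum in (a) has mean $O(r^{14})$. Thus (a) fails with probability $O(1/r)$. By Lemmas \ref{lem:excess} and \ref{lem:fill} and a union bound, for large $r$ condition (b) fails with probability at most
$$(r^{15}+1)^{4r}\big(e^{-\mu r^2}+e^{-cr^4}\big)=O(1/r).$$

Suppose that $Q$ is good and is a maximal flooded square. Its parent is not flooded, so $I_{Q'}\le(2r)^{10}\one$. Lemma \ref{lem:least} and (a) give
$$r^{10}\le|I_Q|\le|I_{Q'}|+\sum_{x\in Q'}M_x\le r^{15}.$$
Since $S\cap Q=S^Q(\eta+I_Q)$, condition (b) yields $\Ex_Q(f,S)\le10\sqrt{\br\alpha}\,|Q|$.

Let $W$ be the union of all such squares $Q$, and fix a large power of two $r_0$. By (\ref{eq:diverge}) and the law of large numbers for the jump instructions, the dyadic square of side $r_0$ containing $o$ is flooded with probability tending to one. In that case $o\in W$, unless some dyadic square of side at least $r_0$ containing $o$ fails to be good. Summing over dyadic sides, the latter has probability $O(1/r_0)$. Taking first $r_0$ and then $n$ large, we get $\Pp(o\notin W)\le\mu$. By subadditivity of the excess and (\ref{eq:trivial}),
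$$\E\,\Ex_V(f,S)\le10\sqrt{\br\alpha}\,|V|+\alpha\mu|V|\le11\sqrt{\br\alpha}\,|V|,$$
because $\alpha\mu\le1\le\br\alpha$. This proves (B).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFG24} A. Asselah, N. Forien and A. Gaudilli\`ere. The critical density for activated random walks is always less than 1. \textit{Ann. Probab.} 52, 2024. arXiv:2210.04779.

\bibitem{ARS22} A. Asselah, L. T. Rolla and B. Schapira. Diffusive bounds for the critical density of activated random walks. \textit{ALEA} 19:457--465, 2022.

\bibitem{For25} N. Forien. A new proof of superadditivity and of the density conjecture for activated random walks on the line. arXiv:2502.02579.

\bibitem{FG22} N. Forien and A. Gaudilli\`ere. Active phase for activated random walks on the lattice in all dimensions. arXiv:2203.02476.

\bibitem{FLRT18} Y. V. Fyodorov, P. Le Doussal, A. Rosso and C. Texier. Exponential number of equilibria and depinning threshold for a directed polymer in a random potential. arXiv:1703.10066.

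\bibitem{HJJM25} C. Hoffman, T. Johnson, M. Junge and J. Meisel. Cutoff for activated random walk. arXiv:2501.17938.

\bibitem{Hu22} Y. Hu. Active phase for activated random walk on $\Z^2$. arXiv:2203.14406.

\bibitem{KM25} H. Kaufman and J. Meisel. Asymptotic behavior of the critical density of activated random walk. arXiv:2512.00720.

\bibitem{LL10} G. F. Lawler and V. Limic. \textit{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{LW15} P. Le Doussal and K. J. Wiese. Exact mapping of the stochastic field theory for Manna sandpiles to interfaces in random media. \textit{Phys. Rev. Lett.} 114:110601, 2015.

\bibitem{LL24} L. Levine and F. Liang. Exact sampling and fast mixing of activated random walk. \textit{Electron. J. Probab.} 29, 2024.

\bibitem{Rol20} L. T. Rolla. Activated random walks on $\Z^d$. \textit{Probab. Surv.} 17:478--544, 2020.

\bibitem{RS12} L. T. Rolla and V. Sidoravicius. Absorbing-state phase transition for driven-dissipative stochastic dynamics on $\Z$. \textit{Invent. Math.} 188:127--150, 2012.

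\bibitem{RSZ19} L. T. Rolla, V. Sidoravicius and O. Zindy. Universality and sharpness in activated random walks. \textit{Ann. Henri Poincar\'e} 20:1823--1835, 2019.

\bibitem{RT18} L. T. Rolla and L. Tournier. Non-fixation for biased activated random walks. \textit{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54:938--951, 2018.

\bibitem{ST18} A. Stauffer and L. Taggi. Critical density of activated random walks on transitive graphs. \textit{Ann. Probab.} 46:2190--2220, 2018.

\bibitem{Tag19} L. Taggi. Active phase for activated random walks on $\Z^d$, $d\ge3$, with density less than one and arbitrary sleeping rate. arXiv:1712.05292.

\end{thebibliography}

\end{document}
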